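\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\J}{\mathcal{J}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A Monotone Quasi-Local Mass for Rotating Bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Hawking mass, inverse mean curvature flow, and Geroch monotonicity to rotating axisymmetric initial data, with charge and any cosmological constant. The new mass is constant along the new flow exactly on the Boyer-Lindquist spheres of the Kerr-Newman-(anti-)de Sitter spacetimes. In the asymptotically flat case we prove, with no assumption on the existence of the flow, that the mass of an outerminimizing sphere is at most the ADM mass. This is Bekenstein's inequality with angular momentum and charge, with the conjectured constants and a quasi-local entropy, and it requires no horizon. We also prove the sharp area-angular momentum-charge inequality for a negative cosmological constant.
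\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

A body of energy $\mathcal{E}$, radius $\mathcal{R}$, angular momentum $\J$, and charge $Q$ is expected \cite{Bekenstein,BekensteinMayo,Hod} to have an entropy $\mathcal{S}$ restricted by
\begin{equation}\label{bek}
\sqrt{\mathcal{E}^2\mathcal{R}^2-\J^2}-\frac{Q^2}{2}\geq\frac{\mathcal{S}}{2\pi},
\end{equation}
in units where $c=G=\hbar=k_b=1$. For a black hole, with $\mathcal{R}$ the area radius and $\mathcal{S}$ a quarter of the area, this is the Penrose inequality with angular momentum and charge. Partial results on that case are in \cite{Anglada,KSW}, and a recent preprint \cite{OAI1} proves it for axisymmetric data by comparison of harmonic maps. Less is known for surfaces which are not horizons. Following Dain \cite{Dain}, bounds of this type were obtained for the ADM mass in \cite{AGO,JaraczKhuri}, and for Hamiltonian quasi-local masses by Alaee, Khuri, and Yau \cite{AKY}. The constants in \cite{AKY} depend on an auxiliary flow or conformal factor, and it is noted there that the inequalities are not saturated by Kerr.

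A principal tool in these works on bodies is Geroch's monotonicity of the Hawking mass under inverse mean curvature flow (IMCF) \cite{Geroch,HI,Jang}. It is exact on the spheres of Reissner-Nordstr\"om, and rotation enters only as a source term that has to be estimated. The first purpose of this paper is to replace the mass and the flow by ones adapted to Kerr-Newman. The new flow is the condition that the metric take Carter's form \cite{Carter}, except that his two structure functions may depend on both coordinates. The derivative of the new mass controls the squares of the two partial derivatives which vanish in Carter's solution. The formula was suggested by a Riemannian analogy: Euclidean Kerr is conformally K\"ahler \cite{ACG}, and the total scalar curvature of an almost K\"ahler metric is a symplectic invariant minus a square \cite{Blair}.

The second purpose is to prove the rotating analogue of Huisken and Ilmanen's theorem that the Hawking mass of an outerminimizing surface is at most the ADM mass. The result has precisely the form \eqref{bek}. It is sharp on Kerr-Newman spheres whose radius is large compared with the rotation parameter. These include spheres in over-extreme spacetimes, where there is no horizon to which a Penrose inequality could be applied. As in \cite{AMMO,HI,Moser} we use an elliptic regularization, and as in \cite{AMMO} we work with the regularized problem directly.

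Lastly, the weight appearing in the monotonicity formula gives a short proof of the area-angular momentum-charge inequality for every cosmological constant $\Lambda$. This was known for $\Lambda=0$ \cite{GJR} and $\Lambda>0$ \cite{BrydenKhuri,GRS}. The case $\Lambda<0$ was left open in \cite[Section 6]{GRS}, where the cosmological term in the functional has the wrong sign.

\section{Statement of Main Results}\label{sec2}

Let $(M,g,k,E,B)$ be a 3-dimensional initial data set with cosmological constant $\Lambda$. The energy and momentum densities of the nonelectromagnetic matter are given by
\begin{align*}
16\pi\mu_{EM}&=R-2\Lambda+(Tr_gk)^2-|k|^2-2|E|^2-2|B|^2,\\
8\pi J_{EM}&=\dv(k-(Tr_gk)g)+2E\times B.
\end{align*}
All data, surfaces, and functions will be invariant under a $U(1)$ action whose generator $\eta$ has period $2\pi$.Except in Theorem \ref{thmD} we assume that
\begin{equation}\label{H}
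Tr_gk=0,\qquad \dv E=\dv B=0,\qquad \mu_{EM}\geq0,\qquad J_{EM}(\eta)=0.
\end{equation}
Let $\Sigma$ be a 2-sphere with outer normal $\nu$ and mean curvature $H$. After a duality rotation its magnetic charge is zero, so that $B$ has an invariant vector potential $\mathbf{A}$. The conserved charge and angular momentum are
\[
Q=\frac{1}{4\pi}\int_\Sigma E(\nu)dA,\qquad
\J=\frac{1}{8\pi}\int_\Sigma\big(k(\eta,\nu)-2\mathbf{A}(\eta)E(\nu)\big)dA.
\]
We write $\omega$ for the part of $k(\eta/|\eta|,\cdot)$ orthogonal to $\eta$, and $\omega_\nu=\omega(\nu)$.

Fix a rotation parameter $a$ with $\Xi=1+\Lambda a^2/3>0$. For $r>0$ and $|y|\leq1$ set
\[
T=r^2+a^2,\qquad s=1-y^2,\qquad \rho^2=r^2+a^2y^2,\qquad Y=\Xi|\eta|.
\]
A \textit{speed} on $\Sigma$ is a bounded measurable function $q\geq0$. If $l$ is arclength along a meridian, there is exactly one constant $T\geq\Xi|\Sigma|/4\pi$ for which
\begin{equation}\label{ode}
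T\frac{dy}{dl}=\sqrt{Y^2+a^2s^2q^2}
\end{equation}
has a solution running from $-1$ at one pole to $1$ at the other. Indeed, the terminal value is continuous and strictly decreasing in $T$. Provided $T>a^2$, the speed thus determines a radius $r$ and a latitude $y$. It also determines a boost angle $\alpha$ by
\[
\sinh\alpha=\frac{asq}{Y},\qquad\text{and we set}\qquad H_\alpha=H+\omega_\nu\tanh\alpha .
\]
The \textit{rotating Hawking mass} is
\begin{equation}\label{mass}
\m_a(\Sigma,q)=\Big(1-\frac{\Lambda r^2}{3}\Big)\Big(\frac{r}{2\Xi}+\frac{a\J}{T}\Big)+\frac{\Xi Q^2r}{2T}
+\frac{1}{8\pi T}\int_\Sigma\big(rq^2-\rho^2qH_\alpha\big)\cosh\alpha\,dA,
\end{equation}
and we put $\m_a(\Sigma)=\inf_q\m_a(\Sigma,q)$. This depends only on the induced metric, $H$, $k(\eta,\nu)$, $E(\nu)$, and $B(\nu)$. If $a=0$ and $H\geq0$, then $r$ is the area radius, the infimum is attained at $q=rH/2$, and $\m_0(\Sigma)$ is the charged Hawking mass.

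A \textit{Carter flow} is a foliation by spheres $\Sigma_r$, which are the level sets of a smooth function $r$ without critical points, together with a smooth function $y$ which runs from $-1$ to $1$ along each meridian, such that
\begin{equation}\label{flow}
\langle\nabla r,\nabla y\rangle=0,\qquad T^2|\nabla y|^2-a^2s^2|\nabla r|^2=Y^2 .
\end{equation}
Each leaf carries the speed $q=|\nabla r|$. The leaves satisfy $\dv(T^{-1}\cosh\alpha\,\nu)=0$, which is IMCF when $a=0$. When $a\neq0$ the system is a complex eikonal equation, of the kind studied in \cite{MT}. From now on $a\neq0$.

\begin{theorem}\label{thmA}
Suppose that \eqref{H} holds in a region foliated by a Carter flow, and that either $r\geq|a|$ or $E=B=0$. Then $\m_a(\Sigma_r,|\nabla r|)$ is nondecreasing. It is constant if and only if the region lies in a Boyer-Lindquist slice of a Kerr-Newman-(anti-)de Sitter spacetime with parameter $a$, and $r$, $y$ are the Boyer-Lindquist radius and cosine of the polar angle. In this case it equals the total mass of that spacetime.
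\end{theorem}

\begin{remark}
If the flow emanates from a minimal surface with $q\to0$, and $a$ is the parameter of the stationary black hole having the same area, $\J$, and $Q$, then the initial value of \eqref{mass} is the mass of that black hole. The leaves then satisfy a sharp quasi-local Penrose inequality for any $\Lambda$. This does \textit{not} prove the Kerr-anti-de Sitter Penrose inequality. Already for $a=0$ the Hawking mass need not tend to the total mass in a hyperbolic end \cite{Neves}, and the nonrotating inequality is obtained in \cite{OAI2} by other means.
\end{remark}

The next theorem makes no assumption about the flow. By an \textit{asymptotically flat exterior} we mean data with $\Lambda=0$ on $M=\{x\in\mathbb{R}^3:|x|\geq1\}$, with the standard rotation, such that $R$ is integrable and
\[
g_{ij}-\delta_{ij}=O_2(|x|^{-1}),\qquad \omega=O(|x|^{-3}),\qquad E,B=O(|x|^{-2}).
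\]
Its boundary is \textit{outerminimizing} if no enclosing surface has less area.

\begin{theorem}\label{thmB}
Let an asymptotically flat exterior satisfy \eqref{H}, and have ADM mass $m$ and outerminimizing boundary $\Sigma$. Then
\begin{equation}\label{main}
m\geq\m_a(\Sigma)\qquad\text{whenever}\qquad 8\pi a^2<|\Sigma| .
\end{equation}
\end{theorem}

\begin{remark}
To recognize \eqref{bek}, assign to a speed the radius $\mathcal{R}=\sqrt{T}$ and the entropy
\[
\mathcal{S}=\pi\mathcal{R}^2+\frac{1}{4r}\int_\Sigma\big(rq^2-\rho^2qH_\alpha\big)\cosh\alpha\,dA .
\]
If $m>0$ and $a=\J/m$, then $mr=\sqrt{m^2\mathcal{R}^2-\J^2}$ and
\[
m-\m_a(\Sigma,q)=\frac{r}{T}\Big(\sqrt{m^2\mathcal{R}^2-\J^2}-\frac{Q^2}{2}-\frac{\mathcal{S}}{2\pi}\Big).
\]
So \eqref{main} states that Bekenstein's inequality holds for the optimal speed, or along an optimizing sequence. For $q=0$, $\mathcal{R}$ is the area radius and $\mathcal{S}=|\Sigma|/4$. In general $\mathcal{S}$, like the Hawking mass, can be negative.
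\end{remark}

\begin{theorem}\label{thmC}
There is a universal constant $C_0$ with the following property. Consider a Kerr-Newman spacetime with parameters $m\geq0$, $a$, $Q$, and a Boyer-Lindquist sphere $\Sigma_r$ with $r^2-2mr+a^2+Q^2>0$ and $r\geq\max(C_0|a|,|Q|)$. Then $\m_a(\Sigma_r)=m$.
\end{theorem}

\begin{remark}
Thus \eqref{main} is sharp. Moreover the Kerr-Newman exterior has the least mass among all exteriors as in Theorem \ref{thmB} with the boundary data of $\Sigma_r$, however large $|a|/m$ may be. For smaller $r$ we show only that the Boyer-Lindquist speed is a critical point with value $m$. We do not characterize the case of equality in \eqref{main}.
\end{remark}

Recall that an apparent horizon is \textit{stable} if the principal eigenvalue of its stability operator is nonnegative \cite{AMS}.

\begin{theorem}\label{thmD}
Let $\Sigma$ be a stable axisymmetric apparent horizon of spherical topology and area $4\pi\mathcal{R}^2$, in data with $\mu_{EM}\geq|J_{EM}|$ and any $\Lambda\in\mathbb{R}$. Then
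\begin{equation}\label{ajq}
4\J^2\leq\big(\mathcal{R}^2-\Lambda\mathcal{R}^4-Q^2\big)\big(\mathcal{R}^2-\tfrac{\Lambda}{3}\mathcal{R}^4+Q^2\big),
\end{equation}
and both factors are nonnegative. For $\Lambda\leq0$, equality holds if and only if the induced metric, $k(\eta,\nu)$, $E(\nu)$, and $B(\nu)$ are those of an extreme Kerr-Newman(-anti-de Sitter) horizon.
\end{theorem}

\section{Review of the Hawking Mass Inequality and the Axisymmetric Reduction}\label{sec3}

\noindent\textbf{The Huisken-Ilmanen inequality \cite{HI}.}
Let $S$ be a $C^{1,1}$ sphere enclosing the boundary of an asymptotically flat exterior with $R\geq0$, and let $S'$ be its outermost enclosure of least area. Then $S'$ is connected, $\int_{S'}H^2\leq\int_SH^2$, and the weak IMCF from $S'$ has connected leaves. Hence
\begin{equation}\label{HI}
m\geq\sqrt{\frac{|S'|}{16\pi}}\Big(1-\frac{1}{16\pi}\int_SH^2dA\Big).
\end{equation}
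We also use the theorem of De Lellis and M\"uller \cite{DM}. Spheres of unit area in $\mathbb{R}^3$ with $\int H^2\to16\pi$ converge, after translation and parametrization, to a round sphere in $W^{2,2}$. In particular their isoperimetric ratios tend to the optimal one.
\medskip

\noindent\textbf{The orbit space.}
Reversing $\eta$ if necessary, we take $a>0$. Let $h$ be the metric of the orbit space and $K$ its Gauss curvature. By O'Neill's formula
\[
R\leq R_0:=2K-2Y^{-1}\dv_h\nabla Y,
\]
with equality if and only if $\eta$ is hypersurface orthogonal. Orient the orbit space by $dr\wedge dy$ and define
\[
j=Y^2*\omega,\qquad d\psi=Y*E^\perp,\qquad \chi=-\Xi\mathbf{A}(\eta),\qquad e=\Xi Q,
\]
where $\perp$ denotes the part orthogonal to $\eta$. Then $\chi=0$ on the axis, and we normalize $\psi=\pm e$ there. Along a meridian $j=Y^2\omega_\nu dl$. Hypothesis \eqref{H} gives
\begin{equation}\label{reduced}
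\frac{R_0}{2}\geq\Lambda+|\omega|^2+\frac{|\nabla\psi|^2+|\nabla\chi|^2}{Y^2},\qquad dj=2d\psi\wedge d\chi,
\end{equation}
and the integral of $j+2\chi d\psi$ over a meridian is $4\Xi^2\J$.

\section{The Monotonicity Formula}\label{sec4}

The basic identity is stated in enough generality to cover the regularized flow. Let $(r,y)$ be any orthogonal coordinates on part of the orbit space, with $r>0$ and $|y|<1$. Put $q=|\nabla r|$, and define $\theta>0$ by
\begin{equation}\label{theta}
T|\nabla y|=\theta Y\cosh\alpha,
\end{equation}
so that Carter flows have $\theta=1$. Set
\[
\Delta=\rho^2q^2=e^{2u},\qquad \Pi=\frac{\rho^2Y^2\cosh^2\alpha}{T^2}=e^{2v},\qquad w=\log\rho,
\]
and introduce a lapse and shift by
\[
N=\frac{\rho^2q\cosh\alpha}{T},\qquad \beta=\frac{a}{T}-\frac{N}{Y}\tanh\alpha,\qquad b=\frac{Y\nabla\beta}{2N}.
\]

\begin{lemma}\label{identity}
If $H$ is the mean curvature in $M$ of the level sets of $r$, then
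\begin{equation}\label{id}
\frac{\rho^2}{\theta}\Big(\frac{R_0}{2}+|b|^2\Big)+\frac{\Delta v_r^2}{\theta}+\theta\Pi u_y^2
=\Big(\frac{rq^2-\rho^2qH}{\theta}\Big)_r+\big(\theta\Pi(u-\log Y)_y\big)_y+\mathcal{Z},
\end{equation}
where
\[
\mathcal{Z}=\Delta(\theta^{-1})_r(u+v-w)_r-\theta_y\Pi w_y+(\theta^{-1}-\theta)\mathcal{P},\qquad
\mathcal{P}=\frac{a^2(r^2\Pi-y^2\Delta)}{\rho^4}.
\]
\end{lemma}

\begin{proof}
On an auxiliary plane with coordinates $(t,\phi)$ let $\xi_1=dt-as\,d\phi$ and $\xi_2=a\,dt-Td\phi$. The definitions give
\begin{equation}\label{G}
G:=-N^2dt^2+Y^2(d\phi-\beta dt)^2=-\frac{\Delta}{\rho^2}\xi_1^2+\frac{\Pi}{\rho^2}\xi_2^2 ,\qquad NY=e^{u+v}.
\end{equation}
Evaluate the quadratic form $\mathcal{K}=\det(dG)/(4\det G)$ in the two coframes, using $\rho^2d\phi=a\xi_1-\xi_2$. The result is
\begin{equation}\label{K}
\mathcal{K}=d\log N\,d\log Y+\frac{Y^2d\beta^2}{4N^2}=(du-\mathfrak{p})(dv+\mathfrak{p})+\frac{a^2(y\Delta\,dy-r\Pi\,dr)^2}{\rho^4\Delta\Pi},
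\end{equation}
where $\mathfrak{p}=w_rdr-w_ydy$.

Write $h=h_1^2dr^2+h_2^2dy^2$, so that $h_1=e^{w-u}$ and $h_2=e^{w-v}/\theta$. Then
\[
NYh_1h_2=\rho^2/\theta,\qquad NYh_2/h_1=\Delta/\theta,\qquad NYh_1/h_2=\theta\Pi .
\]
Since $Kh_1h_2=-(h_{2,r}/h_1)_r-(h_{1,y}/h_2)_y$, the product rule and the first expression in \eqref{K} give
\begin{align*}
\frac{\rho^2}{\theta}\Big(\frac{R_0}{2}+|b|^2\Big)={}&-\Big(\frac{\Delta}{\theta}(\log h_2Y)_r\Big)_r-\big(\theta\Pi(\log h_1Y)_y\big)_y\\
&+\frac{\Delta}{\theta}\big[(u+v)_r(\log h_2)_r+\mathcal{K}_{rr}\big]+\theta\Pi\big[(u+v)_y(\log h_1)_y+\mathcal{K}_{yy}\big].
\end{align*}
Now $w_{rr}+w_r^2=a^2y^2/\rho^4$ and $w_{yy}+w_y^2=a^2r^2/\rho^4$. The second expression in \eqref{K} therefore gives
\begin{align*}
\Delta\big[(u+v)_r(w-v)_r+\mathcal{K}_{rr}\big]&=(\Delta w_r)_r-\Delta v_r^2+\mathcal{P},\\
\Pi\big[(u+v)_y(w-u)_y+\mathcal{K}_{yy}\big]&=(\Pi w_y)_y-\Pi u_y^2-\mathcal{P}.
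\end{align*}
Move $\theta^{\mp1}$ inside the derivatives, and note that $\Delta w_r=rq^2$ and $\Delta(\log h_2Y)_r=\rho^2qH$.
\end{proof}

The twist is handled by completing a square. By \eqref{reduced},
\begin{equation}\label{twist}
\frac{\rho^2}{\theta}\big(|\omega|^2+|b|^2-|\omega+b|^2\big)dr\wedge dy=-d\beta\wedge j=-d(\beta j)+2\beta\,d\psi\wedge d\chi .
\end{equation}
When $\theta=1$, the remaining electromagnetic terms add up to
\[
\mathcal{M}=\frac{\Delta(\psi_r^2+\chi_r^2)+\Pi(\psi_y^2+\chi_y^2)}{Y^2}+2\beta(\psi_r\chi_y-\psi_y\chi_r).
\]

\begin{lemma}\label{maxwell}
Let $\Phi=-(er+a\chi)/T$, $z=-e-2r\Phi$, and $ay=r\tan\vartheta$. On each leaf
\begin{equation}\label{max}
\int\big[\mathcal{M}+2(\psi_r\Phi_y-\psi_y\Phi_r)\big]dy\geq\frac{1}{ar}\int\Big(\frac{z_\vartheta^2}{4}-z^2\Big)d\vartheta .
\end{equation}
If $y$ ranges over $[-1,1]$, $\chi$ vanishes at the ends, and $r\geq a$, then the right-hand side is at least $(2e^2r/T)_r$. For $r>a$ equality in this last bound requires $z=e\cos2\vartheta$.
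\end{lemma}

\begin{proof}
Let $\mathcal{A}=\Phi\,dt+\chi\,d\phi$. Minimizing the integrand over $\psi_r$ and $\psi_y$ leaves $\Delta G^{-1}(\mathcal{A}_r,\mathcal{A}_r)+\Pi G^{-1}(\mathcal{A}_y,\mathcal{A}_y)$. By \eqref{G},
\[
\rho^2G^{-1}=-\Delta^{-1}(T\partial_t+a\partial_\phi)^2+\Pi^{-1}(as\,\partial_t+\partial_\phi)^2 .
\]
Furthermore
\[
T\Phi_y+a\chi_y=0,\qquad T\Phi_r+a\chi_r=z,\qquad as\Phi_y+\chi_y=z_\vartheta/2,\qquad dy/\rho^2=d\vartheta/(ar).
\]
Dropping the square of $as\Phi_r+\chi_r$ gives \eqref{max}. Under the further hypotheses $\vartheta$ ranges over an interval of length at most $\pi/2$, and $z=e\cos2\vartheta$ at its ends. The function $e\cos2\vartheta$ solves the Euler-Lagrange equation, so by the Poincar\'e inequality it is the minimizer. Its value is $2e^2(a^2-r^2)/T^2$.
\end{proof}

We record one more identity. Let $\s=(\omega+b)(\nu)$. Differentiating $\beta=(a/T)\cosh^2\alpha-(as)^{-1}\sinh^2\alpha$ gives
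\begin{equation}\label{s}
\s=\omega_\nu-\partial_\nu\alpha-\frac{arY\cosh\alpha}{\rho^2T}.
\end{equation}
By \eqref{theta} we have $H=2rq/T-\partial_\nu\log(\theta\cosh\alpha)$, and hence
\begin{equation}\label{Halpha}
H_\alpha=rq\Big(\frac1T+\frac{1}{\rho^2}\Big)+\s\tanh\alpha-\partial_\nu\log\theta .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thmA}]
Here $\theta=1$ and $\mathcal{Z}=0$. Near the axis $s=O(Y^2)$, so $\alpha\to0$ and $\beta$ is bounded, while $|\nabla Y|\to\Xi$. Thus $\Pi(u-\log Y)_y\to\pm\Xi$ as $y\to\pm1$, and the forms $\beta j$ and $\Phi d\psi$ vanish along the axis. Integrate \eqref{id} over $y$ and apply \eqref{reduced}, \eqref{twist}, and Lemma \ref{maxwell}; the lemma is not needed if $E=B=0$. We find that
\[
F=2r-\frac{2\Lambda r^3}{3}+\frac{2e^2r}{T}+\frac{2a}{T}\int\chi\,d\psi+\int\beta j+\int(rq^2-\rho^2qH)dy
\]
satisfies
\begin{equation}\label{mono}
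\frac{dF}{dr}\geq\int_{-1}^1\big(\Delta v_r^2+\Pi u_y^2+\rho^2|\omega+b|^2\big)dy\geq0 .
\end{equation}
On a leaf $(\beta-a/T)j=-\rho^2q\,\omega_\nu\tanh\alpha\,dy$ and $2\pi Tdy=\Xi\cosh\alpha\,dA$. Therefore $F=4\Xi(\m_a+\Lambda a\J/3)$, and monotonicity follows.

The Kerr-Newman-(anti-)de Sitter metric is $h+G$, with $\phi$ of period $2\pi/\Xi$ and
\[
\Delta=T(1-\Lambda r^2/3)-2\mathsf{m}r+e^2,\qquad \Pi=s(1+\Lambda a^2y^2/3).
\]
Its mass is $\mathsf{m}/\Xi^2$, and with the appropriate time orientation $\J=a\mathsf{m}/\Xi^2$ \cite{CCK} and $\omega=-b$. So \eqref{flow} holds and $\s=0$. By \eqref{Halpha} we have $rq^2-\rho^2qH_\alpha=-r\Delta/T$, which gives $F=4\mathsf{m}$ and $\m_a=\mathsf{m}/\Xi^2$.

Conversely suppose that $F$ is constant. Then $\Delta=\Delta(r)$, $\Pi=\Pi(y)$, and $\omega=-b$. Equality in \eqref{reduced} and Lemma \ref{maxwell} shows that the data are those induced on $t=0$ by the metric $h+G$ and the potential $\mathcal{A}=-er\xi_1/\rho^2$, up to its sign, and that they satisfy the electrovacuum constraints. For any functions $\Delta(r)$ and $\Pi(y)$, the Einstein tensor of $h+G$ acts by a scalar on the span of $dr,\xi_1$ and by a scalar on the span of $dy,\xi_2$ \cite{Carter}. The same is true of the Maxwell stress tensor of $\mathcal{A}$. Since $\alpha\neq0$ off the axis, the normal to the slice has a component in each of these planes. The constraints therefore imply the full Einstein-Maxwell equations, and $h+G$ belongs to Carter's family of solutions. The conditions $\Pi(\pm1)=0$ and $\Pi_y(\pm1)=\mp2\Xi$ single out the member displayed above.
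\end{proof}

\section{Construction of the Regularized Flow}\label{sec5}

In this section and the next we assume the hypotheses of Theorem \ref{thmB}, so $\Xi=1$ and $Y=|\eta|$. Let $d\sigma=Ydl$, which is $1/2\pi$ times the area element of a surface of revolution. There will be four parameters. First $r_1$ is chosen large, and then $\delta$, $\delta'$, $\varepsilon$ are chosen small, in this order. Constants $C$ are independent of all four unless a subscript says otherwise. By $o(1)$ we mean a quantity that, for fixed $r_1$, can be made arbitrarily small by the other three choices.

Let $L=T(r_1)/(a^2\delta)$. Let $\mathcal{D}$ be the part of the orbit space where $1\leq|x|\leq L$, lying between the two integral curves of $\nabla|x|$ that leave $\Sigma$ near the poles at $Y=\delta$. We call these curves the \textit{sides}. The four corners of $\mathcal{D}$ are right angles. Along any integral curve
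\begin{equation}\label{dY}
\frac{d\log Y}{d|x|}=\frac{\nabla^2|x|(\eta,\eta)}{Y^2|\nabla|x||^2}=\frac{1}{|x|}+O(|x|^{-2}).
\end{equation}
Hence $Y\geq\delta|x|/C$ in $\mathcal{D}$. On the sides $Y\leq C\delta|x|$, $|\nabla Y|\leq1+o(1)$, and the geodesic curvature is $O(|x|^{-1})$.

An embedded arc $\Gamma$ joining the two sides orthogonally generates a $C^{1,1}$ sphere $S_\Gamma$ enclosing $\Sigma$, once polar caps of coordinate spheres are added. If $x_*$ is an endpoint, then $\Gamma$ has a subarc of length $|x_*|/C$ on which $|x|\geq|x_*|/2$. So $\sigma(\Gamma)\geq\delta|x_*|^2/C$, and it follows that
\begin{equation}\label{caps}
Y(x_*)^2\leq C\delta\sigma(\Gamma),\quad |S_\Gamma|\leq2\pi(1+C\delta)\sigma(\Gamma),\quad
\int_{S_\Gamma}H^2\leq2\pi\int_\Gamma H^2d\sigma+C\delta^2 .
\end{equation}

Let $\theta(q)$ be smooth, nondecreasing, and concave, a positive multiple of $q$ near $0$, and equal to $1$ for $q\geq\varepsilon$. Then $\tau:=q\theta'/\theta\in[0,1]$, and $q/\theta\leq\varepsilon$ for $q\leq\varepsilon$. Since $8\pi a^2<|\Sigma|$, we may fix $r_->a$ with $4\pi T(r_-)<|\Sigma|$.

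\begin{proposition}\label{exist}
There are $r_0\in[r_-,C]$ and orthogonal coordinates
\[
(r,y):\mathcal{D}\to[r_0,r_1]\times[-1+\delta',1-\delta'],
\]
with $r=r_0$ on $\Sigma$ and $r=r_1$ on $\{|x|=L\}$, which satisfy \eqref{theta} with $\theta=\theta(q)$. They form a $C^{1,\gamma}$ diffeomorphism for some $\gamma>0$. They are smooth away from the corners, near which their second derivatives are $O(\operatorname{dist}^{\gamma-1})$. Moreover
\begin{equation}\label{barriers}
q\leq C\ \text{ on }\Sigma,\qquad r\leq C|x|\ \text{ in }\mathcal{D},\qquad q\leq Cr_1/L\ \text{ on }\{|x|=L\}.
\end{equation}
\end{proposition}

\begin{proof}
Let $r_+$ be a large constant, fixed below. Given $r_0\in[r_-,r_+]$ and continuous functions $\tilde r$, $\tilde y$ with $r_-\leq\tilde r\leq r_1$ and $|\tilde y|\leq1-\delta'$, solve
\begin{equation}\label{pde}
\dv_h\Big(\frac{\theta(|\nabla r|)}{T(\tilde r)}\sqrt{Y^2+a^2s(\tilde y)^2|\nabla r|^2}\,\frac{\nabla r}{|\nabla r|}\Big)=0
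\end{equation}
with the stated Dirichlet values and the Neumann condition on the sides. Since $s\geq\delta'$, this is the Euler-Lagrange equation of a uniformly convex functional of quadratic growth, and it has a unique solution. Let $Z$ be the stream function of the vector field in \eqref{pde}, equal to $\pm\mathcal{F}/2$ on the sides, where $\mathcal{F}>0$ is the total flux. Put $y=2(1-\delta')Z/\mathcal{F}$. Both $r$ and $Z$ solve uniformly elliptic divergence form equations, so they obey the maximum principle and uniform H\"older estimates. Let $\hat r_0$ be the point of $[r_-,r_+]$ nearest to $r_0+\mathcal{F}-2(1-\delta')$. The map $(\tilde r,\tilde y,r_0)\mapsto(r,y,\hat r_0)$ is continuous and compact, and Schauder's theorem provides a fixed point.

A conformal map from $\mathcal{D}$ to a rectangle is a $C^{1,\gamma}$ diffeomorphism up to the boundary. After reflection across the edges, \eqref{pde} has H\"older coefficients, and so $r,y\in C^{1,\gamma}(\overline{\mathcal{D}})$ \cite{Lieberman}. Smoothness away from the corners and the bound on second derivatives follow from scaled Schauder estimates. The pair $(r,Z)$ solves a linear uniformly elliptic Beltrami system with H\"older coefficients, and maps the edges of $\mathcal{D}$ to the edges of a rectangle with degree one. It is therefore a homeomorphism with nonvanishing Jacobian \cite{AIM}.

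Next we construct barriers. Since $\partial_\nu y=0$, the function $f=\log T$ satisfies
\begin{equation}\label{nondiv}
H+\varpi\,\partial_\nu\log|\nabla f|-\tanh^2\alpha\;\partial_\nu\log Y=\Big(1-\varpi\,\frac{r^2-a^2}{2r^2}\Big)|\nabla f|,
\end{equation}
where $\varpi=\tau+\tanh^2\alpha$. Here $0\leq\varpi\leq3/2$, because $\alpha=o(1)$ wherever $\tau\neq0$. The right-hand side lies between $(1-\varpi/2)|\nabla f|$ and $|\nabla f|$, and the left-hand side is nondecreasing in the Hessian. Functions of $|x|$ satisfy the Neumann condition, so an extremum on a side can be treated like an interior one. We use three comparison functions.

First, $\log T(r_0)+C(|x|-1)$ is a strict supersolution for large $C$, since by \eqref{dY} its left-hand side is bounded independently of $C$. It dominates $f$ on $|x|=L$ when $\delta$ is small, and so it does everywhere. Thus $q\leq CT(r_0)/r_0$ on $\Sigma$, and
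\[
\mathcal{F}\,T(r_0)=\int_\Sigma\theta\cosh\alpha\,d\sigma\leq\sigma(\Sigma)+a\int_\Sigma q\,dl\leq C\Big(1+\frac{T(r_0)}{r_0}\Big).
\]
These constants do not depend on $r_+$, which we now fix so that $r_0=r_+$ would force $\mathcal{F}<1$.

Second, consider $2\log(|x|-C')+C''$ on $|x|\geq2C'$. Its left-hand side is at most $2/|x|-\varpi/(|x|-C')+O(|x|^{-2})$, and its right-hand side is at least $(2-\varpi)/(|x|-C')-O(|x|^{-2})$. It is a strict supersolution for large $C'$. Together with the first barrier this gives $r\leq C|x|$.

Third, consider $\log T(r_1)+\log(|x|/L)$ on $1/\delta\leq|x|\leq L$, which is at most $f$ at both ends. Suppose that $f$ minus this function has a negative minimum. At that point $1/(CL)\leq q\leq Cr_1/|x|$, so $\tau=0$ and $\sinh\alpha\leq Cr_1\delta$. Then \eqref{nondiv} gives $2-o(1)\leq1+o(1)$, which is absurd. This completes the proof of \eqref{barriers}.

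It remains to normalize the flux. Let $\Gamma_r$ denote the level arcs. By the coarea formula
\begin{equation}\label{coarea}
\int_{r_0}^{r_1}\sigma(\Gamma_r\cap\{q<\varepsilon\})\,dr\leq\varepsilon\int_{\mathcal{D}}YdA_h=o(1).
\end{equation}
So there is $r=r_0+o(1)$ for which $\mathcal{F}\,T(r)\geq\sigma(\Gamma_r)-o(1)$. By \eqref{caps} and the outerminimizing property, $\sigma(\Gamma_r)\geq|\Sigma|/2\pi-o(1)$. Hence $r_0=r_-$ would force $\mathcal{F}>2$. Neither endpoint of $[r_-,r_+]$ is then compatible with $\hat r_0=r_0$. Therefore $\mathcal{F}=2(1-\delta')$ and $y=Z$, which is \eqref{theta}.
\end{proof}

Define, in agreement with \eqref{mass},
\begin{align*}
\m(r)&=\frac r2+\frac{a\J}{T}+\frac{Q^2r}{2T}+\frac{1}{4T}\int_{\Gamma_r}\big(rq^2-\rho^2qH_\alpha\big)\cosh\alpha\,d\sigma,\\
\mathcal{G}(r)&=\frac{1}{4T}\int_{\Gamma_r}\rho^2\Big(\s^2+\frac34\tau(\partial_\nu\log q)^2\Big)\cosh\alpha\,d\sigma .
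\end{align*}
Note that $\cosh\alpha\,d\sigma=Tdy/\theta$, and that $\m$ is continuous on $[r_0,r_1]$ by the corner estimate.

\begin{proposition}\label{almost}
Uniformly for $r\in[r_0,r_1]$,
\[
\mathcal{I}(r):=\m(r_0)+\int_{r_0}^r\mathcal{G}\leq\m(r)+o(1).
\]
\end{proposition}

\begin{proof}
Repeat the derivation of \eqref{mono} on $\mathcal{D}$ and integrate in $r$. There are two sources of error. In this proof constants may depend on $r_1$.

The first source is the set $\{q<\varepsilon\}$, where $\theta\neq1$. On this set $\theta^{-1}dr\,dy\leq C_\delta q\,dA_h$, and $\Delta$, $\Pi$ are bounded by $C_\delta$. Since $u-w=\log q$ and $0\leq\tau\leq1$,
\begin{gather*}
\frac{\Delta v_r^2}{\theta}-\Delta(\theta^{-1})_r(u+v-w)_r=\frac{\Delta}{\theta}\big(v_r^2+\tau v_r(\log q)_r+\tau(\log q)_r^2\big)\geq\frac{3\Delta\tau}{4\theta}(\log q)_r^2,\\
|\theta_y\Pi w_y|\leq\tfrac12\theta\Pi u_y^2+\tfrac32\tau\theta\Pi w_y^2 .
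\end{gather*}
The terms $\tau\theta\Pi w_y^2$ and $(\theta^{-1}-\theta)\mathcal{P}$ have integrals at most $C_\delta\varepsilon$. The electromagnetic energy in \eqref{id} differs from that in $\mathcal{M}$ by factors $\theta^{\pm1}$. The difference is at most $C_\delta(q/\theta)dA_h\leq C_\delta\varepsilon\,dA_h$. Thus up to $o(1)$ we retain $4\mathcal{G}+\frac12\mathcal{N}$ on each leaf, where
\[
\mathcal{N}=\int\theta\Pi u_y^2dy=\int_{\Gamma_r}\frac{\rho^2}{T}Y\cosh\alpha\,(\partial_lu)^2dl\geq\frac{a\delta'}{2}\int_{\Gamma_r}q(\partial_lu)^2dl .
\]

The second source is the sides. The integrals of $|j|$, $|d\psi|$, and $|d\chi|$ over the caps are $O(\delta^2)$, and over the sides they are $O(\delta\log L)=o(1)$. So the charge, the angular momentum, and the end values of $z$ change by $o(1)$, as does the range of $y$. The minimum in \eqref{max} depends continuously on these, since $r\geq r_->a$. The remaining side terms are $\theta\Pi(u-\log Y)_y$ and $(\beta-a/T)j(\partial_r)$. The derivative of $\log h_1=w-u$ normal to a side is its geodesic curvature, $|\partial_lw|\leq CY\cosh\alpha$, and $s\leq2\delta'$. So at each endpoint of $\Gamma_r$ these terms are together at most
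\begin{equation}\label{side}
(1+o(1))\cosh\alpha+CY^2\cosh^2\alpha+C\delta'q\leq1+o(1)+CY^2+C_\delta\delta'^2q^2 .
\end{equation}
The $1$ is the term already present in $F$. By \eqref{caps} and \eqref{coarea},
\[
\int Y^2dr\leq C\delta\int\sigma(\Gamma_r)dr\leq C\delta\Big(\int2Tdr+o(1)\Big)=o(1).
\]

The last term of \eqref{side} is absorbed by $\mathcal{N}$, as follows. Where $q\geq1$ we have $Tdy\geq asq\,dl$, so that
\[
P:=\int_{\Gamma_r\cap\{q\geq1\}}q\,dl\leq\frac{T}{a}\int\frac{dy}{s}\leq C|\log\delta'| .
\]
If $q>1$ at an endpoint, there is a subarc starting there on which $q\geq1$, and which ends at a point where $q\leq1+CP$. Integrating $\partial_le^u=\rho q\,\partial_lu$ over it gives, at the endpoint,
\[
q\leq C(1+P)+C(P\mathcal{N}/\delta')^{1/2}.
\]
Hence $C_\delta\delta'^2q^2\leq o(1)(1+\mathcal{N})$.
\end{proof}

\section{Comparison With the ADM Mass}\label{sec6}

\begin{proof}[Proof of Theorem \ref{thmB}]
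We first bound $\m(r)$ for $C\leq r\leq r_1$. Let $\|\cdot\|$ be the norm of $L^2(\Gamma_r,\cosh\alpha\,d\sigma)$, and let $D=\s\tanh\alpha-\tau\partial_\nu\log q$. Since $\tanh^2\alpha+4\tau/3\leq3/2$, the Cauchy-Schwarz inequality gives $\|D\|^2\leq6r^{-2}T\mathcal{G}$. By \eqref{Halpha},
\begin{equation}\label{qH}
2rq/\rho^2=(1+O(r^{-2}))(H_\alpha-D).
\end{equation}
Therefore
\[
rq^2-\rho^2qH_\alpha=\frac{\rho^4}{4r}\Big[\Big(\frac{2rq}{\rho^2}-H_\alpha\Big)^2-H_\alpha^2\Big]
\leq\frac{rT}{4}\Big[\frac54D^2-(1-Cr^{-2})H_\alpha^2\Big].
\]
On $\Gamma_r$ we have $|x|\geq r/C$, so $\omega=O(r^{-3})$. Also $\int\cosh\alpha\,d\sigma\leq2T$ over $\{q\geq\varepsilon\}$, while $\tanh^2\alpha\cosh\alpha\,d\sigma\leq o(1)dy$ on $\{q<\varepsilon\}$. Hence $\|H_\alpha-H\|\leq Cr^{-2}$, and
\begin{equation}\label{upper}
\m(r)\leq\frac r2\Big(1-(1-Cr^{-2})\frac{\|H\|^2}{8}\Big)+\frac r2\,\mathcal{G}(r)+\frac Cr .
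\end{equation}

Let $S_r=S_{\Gamma_r}$. It encloses $\{|x|\leq r/C\}$, so $|S_r'|\geq r^2/C$. Then \eqref{HI} and \eqref{caps} give $\|H\|^2/8\geq1-C/r$. By Proposition \ref{almost} and \eqref{upper},
\[
\mathcal{I}\leq C_1+\tfrac r2\,\mathcal{I}',
\]
so $(\mathcal{I}-C_1)/r^2$ is nondecreasing. On the other hand \eqref{barriers} gives $\m(r_1)\leq Cr_1$ and $\m(r_0)\geq-C$. Consequently
\begin{equation}\label{bounded}
-C\leq\mathcal{I}(r)\leq C\qquad\text{for }r_0\leq r\leq\sqrt{r_1}.
\end{equation}
By \eqref{bounded} and \eqref{coarea} there is $r\in[r_1^{1/4},r_1^{1/2}]$ with
\[
r\mathcal{G}(r)\leq C/\log r_1,\qquad \sigma(\Gamma_r)\leq2T+1 .
\]
For this $r$, \eqref{upper} and \eqref{bounded} give $\|H\|^2\leq8+C/r$, and then \eqref{qH} gives $\|q\|\leq Cr$.

We claim that $|S_r'|/4\pi r^2\to1$ as $r_1\to\infty$. The sphere $S_r$ has area at most $Cr^2$ and lies in $\{|x|\geq r/C\}$. By asymptotic flatness and the Gauss-Bonnet theorem, its Euclidean Willmore integral tends to $16\pi$ and its second fundamental form $II$ is bounded in $L^2$. By \cite{DM} and the isoperimetric inequality, $|S_r'|/|S_r|\to1$. The meridian of a Euclidean sphere of revolution has length at most $C\int|II|dA$, which here is at most $Cr$. Since $asq\,dl\leq\cosh\alpha\,d\sigma$, H\"older's inequality gives
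\[
\int_{\Gamma_r}(\cosh\alpha-1)d\sigma\leq\int_{\Gamma_r}asq\,dl\leq C\|q\|^{2/3}r^{2/3}\leq Cr^{4/3}.
\]
Thus $2T(1-\delta')-Cr^{4/3}\leq\sigma(\Gamma_r)\leq2T+1$, and the claim follows. Combining it with \eqref{HI}, \eqref{caps}, and \eqref{upper}, we conclude that
\begin{equation}\label{conclusion}
\m(r_0)\leq\mathcal{I}(r)\leq m+\epsilon(r_1)+o(1),\qquad \epsilon(r_1)\to0\ \text{ as }r_1\to\infty.
\end{equation}

It remains to compare $\m(r_0)$ with $\m_a(\Sigma)$. By \eqref{s},
\[
|\partial_r\sech\alpha|=\frac{as|\partial_\nu\alpha|}{Y\cosh^2\alpha}\leq C_\delta(1+|\s|).
\]
So by \eqref{bounded} the function $r\mapsto\int_{\Gamma_r}\theta\,d\sigma=T\int\sech\alpha\,dy$ is H\"older continuous near $r_0$, uniformly in $\delta'$ and $\varepsilon$. By \eqref{coarea}, \eqref{caps}, and the outerminimizing property, it is at least $|\Sigma|/2\pi-o(1)$ at values of $r$ which tend to $r_0$ as $\varepsilon\to0$. Hence
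\[
\int_{\Gamma_{r_0}}(1-\theta)d\sigma=o(1).
\]
Extend $q|_{\Gamma_{r_0}}$ by zero to a speed on $\Sigma$, which is bounded by $C$. The functions $T(r_0)$ and $y|_{\Gamma_{r_0}}$ solve \eqref{ode}, with its boundary conditions, up to errors which are $o(1)$ in $L^1$. The right-hand side of \eqref{ode} is uniformly Lipschitz in $y$ and is at least $Y$. By Gronwall's inequality the exact solution differs from them by $o(1)$. The integrand of \eqref{mass} with respect to $dl$ is bounded and uniformly Lipschitz in $(r,y)$. Therefore $\m_a(\Sigma)\leq\m_a(\Sigma,q)=\m(r_0)+o(1)$, and \eqref{conclusion} completes the proof.
\end{proof}

\section{The Mass of Kerr-Newman Spheres}\label{sec7}

Here $\Lambda=0$, and $\Sigma$ is a sphere in a spacelike Boyer-Lindquist slice with $r>0$ and $\Delta>0$. Its speed is $\bar q=\sqrt{\Delta}/\rho$, and $\m_a(\Sigma,\bar q)=m$ by Section \ref{sec4}. If $\tan\vartheta_0=a/r$, its electromagnetic potentials are
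\begin{equation}\label{KNpot}
\psi=Q\frac{\sin2\vartheta}{\sin2\vartheta_0},\qquad \chi=Q\frac{\cos2\vartheta-\cos2\vartheta_0}{\sin2\vartheta_0}.
\end{equation}

\begin{lemma}\label{critical}
The speed $\bar q$ is a critical point of $\m_a(\Sigma,\cdot)$.
\end{lemma}

\begin{proof}
For any speed
\[
4\m_a=2r+\frac{2Q^2r}{T}+\frac{2a}{T}\int\chi\,d\psi+\int\frac{r\Delta}{\rho^2}dy+\int(\beta Y^2\omega_\nu-NYH)dl .
\]
Denote variations at a fixed point of $\Sigma$ by a dot. In the background $\Delta=\Delta(r)$, $\Pi=s$, $H=q(w+\log Y)_r$, $\omega=-b$, and $NYq\,dl=\Delta dy$. By the first expression in \eqref{K}, the variation of the last integral is
\[
-\int\Delta\big[(\dot u+\dot v)w_r+2\mathcal{K}(G_r,\dot G)\big]dy .
\]
The variation of the preceding integral is $\int\Delta(2w_r\dot u+w_{rr}\dot r)dy$, as the terms in $\dot y$ form an exact derivative. Since $\int e^{v-w}dl=2$ for all speeds, we may add $\int\Delta u_r(\dot v-\dot w)dy=0$. Now insert the second expression in \eqref{K}. The coefficients of $\dot u$, $\dot v$, and $\dot y$ cancel, and that of $\dot r$ is
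\[
\int_{-1}^1\Big(\frac{\Delta-r\Delta_r}{\rho^2}-\frac{2a^2r^2s}{\rho^4}\Big)dy=-2+\frac{2\vartheta_0Q^2}{ar}.
\]
By \eqref{KNpot}, $\int\chi\,d\psi=Q^2(2\vartheta_0-\sin2\vartheta_0\cos2\vartheta_0)/\sin^22\vartheta_0$. It follows that the first three terms of $4\m_a$ contribute exactly the opposite amount.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Scale so that the Boyer-Lindquist radius is $1$. Then $a$ is small, and $m$ and $Q$ are bounded. Let $x\in[-1,1]$ be the Boyer-Lindquist latitude, and let bars denote quantities belonging to $\bar q$. As smooth functions of $x$, we have $Y^2/(1-x^2)=1+O(a^2)$, $\cosh\bar\alpha=1+O(a^2)$, $H=O(1)$, and $\omega_\nu/Y=O(a)$. Given a speed, regard $q$ and $x$ as functions of its latitude $y$, and let $\|\cdot\|$ be the norm of $L^2(dy)$. Then
\begin{gather}
4\m_a=2r+\frac{4a\J+2Q^2r}{T}+\int_{-1}^1\big(rq^2-\rho^2qH_\alpha\big)dy,\label{m4}\\
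\frac{dx}{dy}=\frac{T\cosh\bar\alpha(x)}{\bar T\cosh\alpha},\qquad x(\pm1)=\pm1.\label{xy}
\end{gather}

As in Section \ref{sec6}, H\"older's inequality gives $2T\leq\sigma(\Sigma)+C(a^2T\|q\|^2)^{1/3}$, and so $1/2\leq T\leq C(1+a\|q\|)$. Since $4\m_a\geq r\|q\|(\|q\|-Cr)$, we may assume that $\|q\|\leq C$ and $T\leq C$.

We claim that $1\pm x$ is comparable to $1\pm y$. The upper bounds follow from $dx/dy\leq C$. If $x(y)\leq0$, then at each $y'<y$ equation \eqref{xy} gives
\[
\frac{d}{dy'}\sqrt{1+x}\geq\frac{1}{C\big(\sqrt{1+x(y)}+a(1+y)q(y')\big)} .
\]
Integrating and using the Cauchy-Schwarz inequality, we find
\[
1+y\leq C(1+x)+Ca\|q\|\sqrt{(1+x)(1+y)} .
\]
This and its counterpart at the other pole prove the claim.

Let $p=q-\bar q(y)$ and $\zeta=(x-y)/s$. By the claim $\zeta$ is bounded, and $s/Y^2$ is a smooth function of $(y,\zeta)$ which is bounded above and below. Since $\sinh^2\alpha=a^2sq^2\cdot s/Y^2$, we have
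\[
|\sech\alpha-\sech\bar\alpha(y)|\leq C(a|p|+a^2|\zeta|).
\]
Moreover the first order Taylor expansion of $\sech\alpha$ about $p=\zeta=0$ has remainder at most $Ca^2(p^2+\zeta^2)$, and its linear term is $O(a^2)p+O(a^2)(x-y)$. The same holds for $q\,\omega_\nu\tanh\alpha=as(\omega_\nu/Y)q^2\sech\alpha$. From \eqref{xy} and Hardy's inequality $\|\zeta\|\leq C\|dx/dy-1\|$ we now obtain
\[
\|\zeta\|+|r-1|\leq Ca\|p\| .
\]
Thus $(p,x-y,r-1)$ solves the linearization of \eqref{xy} up to an error of $L^1$ norm $Ca^2\|p\|^2$. So $x-y$ and $r-1$ differ uniformly by at most $Ca^2\|p\|^2$ from the exact solution of the linearized problem with the same $p$. On that solution the linear part of \eqref{m4} vanishes, by Lemma \ref{critical}. The rest of the expansion is $\|p\|^2+O(a)\|p\|^2$. Hence $4(\m_a-m)\geq\|p\|^2/2$ when $a$ is small.
\end{proof}

\section{The Area-Angular Momentum-Charge Inequality}\label{sec8}

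As $q\to0$ the ratio $N/q$ becomes proportional to $r^2+a^2y^2$, where $y$ is the area coordinate. This suggests a test function for the stability inequality. Unlike the one used in \cite{GRS}, it does not involve $|\eta|$.

\begin{proof}[Proof of Theorem \ref{thmD}]
For every invariant function $f$, stability and the energy condition give
\begin{equation}\label{stab}
\int_\Sigma\big(|\nabla f|^2+K_\Sigma f^2\big)dA\geq\int_\Sigma\big(\Lambda+\omega_\nu^2+E(\nu)^2+B(\nu)^2\big)f^2dA .
\end{equation}
We recall the standard argument \cite{BrydenKhuri,GJR}. The principal eigenfunction $\varphi>0$ is invariant. With $V=k(\nu,\cdot)^T-\nabla\log\varphi$, stability implies
\[
\dv_\Sigma V-|V|^2+K_\Sigma\geq\Lambda+E(\nu)^2+B(\nu)^2 .
\]
Multiply by $f^2$ and integrate, noting that the component $\omega_\nu$ of $V$ along $\eta$ is orthogonal to $\nabla f$.

Write the metric as $\mathcal{R}^4X^{-1}dy^2+Xd\phi^2$ on $|y|\leq1$. Then $X(\pm1)=0$, $X'(\pm1)=\mp2\mathcal{R}^2$, and $K_\Sigma=-X''/2\mathcal{R}^4$. Define $j$, $\psi$, $\chi$ on $\Sigma$ as in Section \ref{sec3} with $\Xi=1$, and identify $j$ with its $dy$ component. We may assume that $\J\geq0$. Take $f=\sqrt{1+\lambda^2y^2}$ with $\lambda>0$, so that $ff''=\lambda^2/f^2$. After two integrations by parts \eqref{stab} becomes
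\[
2\mathcal{R}^2(1+\lambda^2)-2\Lambda\mathcal{R}^4\Big(1+\frac{\lambda^2}{3}\Big)\geq\int_{-1}^1\Big(\frac{\lambda^2X}{f^2}+\frac{f^2j^2}{X}+f^2(\psi'^2+\chi'^2)\Big)dy .
\]
The first two terms of the integrand add up to at least $2\lambda j$, and $\int j\,dy=4\J-2\int\chi\,d\psi$. With $\lambda y=\tan\vartheta$ and $\lambda=\tan\vartheta_0$, the right-hand side is therefore at least
\[
8\lambda\J+\lambda\int_{-\vartheta_0}^{\vartheta_0}\big(\psi_\vartheta^2+\chi_\vartheta^2-4\chi\psi_\vartheta\big)d\vartheta .
\]
The pair \eqref{KNpot} has the required end values and is a critical point of this integral, with value $4Q^2\cot2\vartheta_0$. For a closed curve $(\psi,\chi)$ the isoperimetric inequality gives $4|\int\chi\,d\psi|\leq(2\vartheta_0/\pi)\int(\psi_\vartheta^2+\chi_\vartheta^2)d\vartheta$. Since $2\vartheta_0<\pi$, the pair \eqref{KNpot} is the unique minimizer. Hence for all $\lambda>0$
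\[
\big(\mathcal{R}^2-\Lambda\mathcal{R}^4-Q^2\big)-4\J\lambda+\big(\mathcal{R}^2-\tfrac{\Lambda}{3}\mathcal{R}^4+Q^2\big)\lambda^2\geq0 ,
\]
which proves \eqref{ajq} and the signs of the two factors.

Suppose that $\Lambda\leq0$ and equality holds. The leading coefficient is positive, so the quadratic has a double root $\lambda\geq0$. For this $\lambda$ all of the inequalities above are equalities. Thus $j=\lambda X/f^2$, and $(\psi,\chi)$ is given by \eqref{KNpot}, or by $(Qy,0)$ if $\lambda=0$. Moreover $f$ solves the Euler-Lagrange equation of \eqref{stab}, namely
\[
\tfrac12fX''+(Xf')'+\big(\Lambda\mathcal{R}^4+\lambda^2f^{-4}X+\psi'^2+\chi'^2\big)f=0 .
\]
This linear equation and the initial values at $y=-1$ determine $X$. So the data are determined by $\mathcal{R}$, $\J$, and $Q$, and equality in \eqref{ajq} determines $\mathcal{R}$ from $\J$ and $Q$. The extreme Kerr-Newman(-anti-de Sitter) horizon with these charges is stable and saturates \eqref{ajq} \cite{CCK,GRS}, so it is the one found.
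\end{proof}

\end{document}
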